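\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathsf{H}}

\title{Optimal Scarring of Logarithmic-scale Quasimodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\em Abstract:} Brooks showed that $(\epsilon/\log r)$-quasimodes on a compact hyperbolic surface can place positive mass on a closed geodesic. We raise this mass to an explicit function $m(\epsilon/2)=\epsilon/2+O(\epsilon^2)$, and show that full concentration is possible exactly when $\epsilon\geq 2\pi$. Both results hold in variable negative curvature, with $\epsilon$ divided by the Lyapunov exponent of the geodesic. For almost every metric in a smooth random conformal perturbation of any negatively curved surface, we prove that this mass is optimal for every $\epsilon$. For such random metrics, in any dimension, all $o(1/\log r)$-quasimodes equidistribute. In particular Quantum Unique Ergodicity holds almost surely.

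\section{Introduction}\label{intro}

A basic question of quantum chaos is how much of a high-frequency wave can stay on an unstable closed orbit. For eigenfunctions in negative curvature the expected answer is ``none'': the Quantum Unique Ergodicity (QUE) Conjecture \cite{RS} predicts that they equidistribute. It is known for Hecke eigenfunctions on arithmetic surfaces \cite{Li}, and is open in general; see \cite{No}. The obstacle is that waves of frequency $r$ follow the classical flow only up to the Ehrenfest time, a fixed multiple of $\log r$. For quantized cat maps, a wave packet can reassemble after that time, and QUE fails \cite{FNDB}.

Let $M$ be a closed connected manifold of dimension $d\geq2$ with negative sectional curvature. As in \cite{Br}, a unit vector $\psi\in L^2(M)$ is an $(\epsilon/\log r)$-{\bf quasimode} with approximate parameter $r$ if
$$\|(\Delta+\tfrac14+r^2)\psi\|\leq \frac{\epsilon\, r}{\log r}.$$
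A {\bf quantum limit} of a sequence $\psi_j$, with $r_j\to\infty$, is a limit point of the distributions $a\mapsto\langle \Op_{1/r_j}(a)\psi_j,\psi_j\rangle$. It is a probability measure on $S^*M$, invariant under the geodesic flow $\Phi^t$. For $\epsilon\geq0$, let $\mathcal Q_\epsilon$ be the set of quantum limits of $((\epsilon+o(1))/\log r)$-quasimodes. For an invariant probability measure $\nu$, write $h_{KS}(\nu)$ for its entropy and $\lambda_\nu$ for the $\nu$-average of the sum of the positive Lyapunov exponents. A closed orbit $\xi\subset S^*M$ carries the invariant probability measure $\delta_\xi$, and we abbreviate $\lambda_\xi=\lambda_{\delta_\xi}$. On a hyperbolic surface $\lambda_\nu=1$ for all $\nu$.

Brooks \cite{Br} proved that on a hyperbolic surface, for every $\epsilon>0$, some $\mu\in\mathcal Q_\epsilon$ has $\mu(\xi)>0$. He conjectured that $\mathcal Q_0$ contains only Liouville measure. Eswarathasan and Nonnenmacher \cite{EN} treated arbitrary hyperbolic closed orbits on surfaces. In the present normalization, they obtained
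\begin{equation}\label{ENbound}
\mu(\xi)\geq \frac{\epsilon}{3\sqrt3\,\pi\lambda_\xi}+O(\epsilon^2),
\end{equation}
and $\mu=\delta_\xi$ when $\epsilon>2\pi\lambda_\xi$. Eswarathasan and Silberman \cite{ES} extended the construction to hyperbolic manifolds and to arbitrary invariant measures. In the opposite direction, measures in $\mathcal Q_0$ obey entropy bounds \cite{An,AN,Ri} and, on surfaces, have full support \cite{DJ,DJN}. Entropy bounds for spectral windows of small logarithmic width are given in \cite{Es}. These bounds still allow a measure in $\mathcal Q_0$ to put half of its mass on $\xi$.

Our results are expressed through the function
\begin{equation}\label{defm}
m(\sigma)=\inf_{0<k<\pi}\Big(\sin^2\frac k2+\frac{\sigma^2}{k^2}\cos^2\frac k2\Big),\qquad\sigma\geq0.
\end{equation}
It is continuous and nondecreasing, and equals $1$ exactly when $\sigma\geq\pi$. Taking $k^2=2\sigma$ shows $m(\sigma)\leq\sigma$. Since the bracket is at least $\sigma\sin k/k$, and near-minimizers have $k^2=O(\sigma)$, we have $m(\sigma)=\sigma+O(\sigma^2)$.

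\begin{Theorem}\label{lower}
Let $M$ be any closed negatively curved surface, $\xi$ a closed geodesic, and $\epsilon>0$. There is a sequence of $(\epsilon/\log r)$-quasimodes whose quantum limit satisfies
$$\mu(\xi)\geq m(\epsilon/2\lambda_\xi).$$
More generally, for any invariant probability measure $\nu$ there is such a sequence with $\mu\geq m(\epsilon/2\lambda_\nu)\,\nu$.
\end{Theorem}

For small $\epsilon$ this improves (\ref{ENbound}) by the factor $3\sqrt3\pi/2\approx8.16$. The remaining theorems show that the function $m$ is the right one.

\begin{Theorem}\label{threshold}
On any closed negatively curved surface, $\delta_\xi\in\mathcal Q_\epsilon$ if and only if $\epsilon\geq2\pi\lambda_\xi$.
\end{Theorem}

To treat all $\epsilon$ we let the metric vary. Fix any smooth negatively curved metric $g_0$, with a real orthonormal Laplace eigenbasis $e_1,e_2,\dots$ ordered by eigenvalue. Let $\omega_1,\omega_2,\dots$ be independent and identically distributed, with a smooth density supported in $[-1,1]$. Put
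\begin{equation}\label{model}
g_\omega=e^{2\phi_\omega}g_0,\qquad \phi_\omega=\sum_{k\geq1}c_k\omega_ke_k,\qquad c_k=\tau e^{-(\log k)^2}.
\end{equation}
These metrics form a compact family in $C^\infty$. We take any $\tau>0$ small enough that all of them are negatively curved.

\begin{Theorem}\label{upper}
For almost every $\omega$, the following hold on $(M,g_\omega)$ for every $\epsilon\geq0$ and every $\mu\in\mathcal Q_\epsilon$.
\begin{enumerate}
\item[(a)] If $d=2$, then $\mu(\xi)\leq m(\epsilon/2\lambda_\xi)$ for every closed geodesic $\xi$.
\item[(b)] In any dimension, $h_{KS}(\mu)\geq\lambda_\mu-(d-1)\epsilon/2$.
\item[(c)] If $\epsilon=0$, then $\mu$ is Liouville measure. In particular $(M,g_\omega)$ satisfies QUE.
\end{enumerate}
\end{Theorem}

Thus for almost every surface of the family, and every $\xi$ and $\epsilon$,
$$\max_{\mu\in\mathcal Q_\epsilon}\mu(\xi)=m(\epsilon/2\lambda_\xi).$$
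When $d=2$, Theorem~\ref{lower} also shows that the coefficient $1/2$ in (b) cannot be lowered. Since $g_0$ is arbitrary and $\tau$ may be arbitrarily small, the conclusions of Theorem~\ref{upper} hold on a $C^\infty$-dense set of negatively curved metrics. The theorem does not apply to any prescribed metric, however. {\em Brooks's conjecture in constant curvature, and the optimality of $m$ there for $\epsilon<2\pi$, remain open.}

The quasimodes are built in section~\ref{construction}. As in \cite{FNDB,VS,Br,EN}, we average a wave packet over time. We average far beyond the Ehrenfest time, and use a harmonic function to find a frequency at which the unknown returns of the packet can only help.

For the converse we weight the propagator by an observable, and express it as a sum over geodesics of length up to $K\log r$, with $K$ arbitrary (section~\ref{weighted}). This is a form of the dispersive and pressure estimates of \cite{Be,An,NZ}. In section~\ref{cancellation} we prove square-root cancellation in this sum for almost every metric. The point is that two geodesics have correlated phases only if they have nearly the same image in $M$, and each geodesic has only $r^{o(1)}$ such partners. Complex interpolation then gives bounds on quasimodes (section~\ref{deloc}). This step is related to the entropic uncertainty principle used in \cite{AN}, and to the trace inequalities of \cite{SBT}. Generic cancellation of this kind was conjectured for partially expanding maps in \cite{FW}; see \cite{Go} for random roof functions. Random perturbations of the Laplacian that depend on the frequency were studied in \cite{ER,IV}, whereas here one smooth metric serves for all frequencies.

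\section{Construction of the Quasimodes}\label{construction}

\subsection{The square well}
Write $\hat f(x)=\int f(t)e^{-itx}dt$ and $J=[-\frac12,\frac12]$. For $0<k<\pi$ put
$$\kappa=k\tan\frac k2,\qquad\beta=k^2+\kappa^2,\qquad f_k(t)=\cos(kt)1_J(t).$$
The map $k\mapsto\kappa$ is an increasing bijection onto $(0,\infty)$. We have $\kappa^2/\beta=\sin^2(k/2)$, and (\ref{defm}) reads
\begin{equation}\label{defm2}
m(\sigma)=\inf_k\frac{\sigma^2+\kappa^2}{\beta}.
\end{equation}

\begin{Lemma}\label{well}
For $f\in L^2(J)$ we have
$\int\frac{|\hat f(x)|^2}{x^2+\kappa^2}dx\leq\frac1\beta\int|\hat f(x)|^2dx$,
with equality for $f=f_k$.
\end{Lemma}

{\em Proof:} Extend $\cos(kt)$ from $J$ by $\cos(k/2)e^{-\kappa(|t|-1/2)}$. The result is a $C^1$ function $F$ with $-F''+\kappa^2F=\beta f_k$. So $f_k$ is a positive eigenfunction, with eigenvalue $1/\beta$, of the operator on $L^2(J)$ with positive kernel $e^{-\kappa|s-t|}/2\kappa$. By Schur's test this operator has norm $1/\beta$. $\Box$

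\medskip
Call a function {\bf band-limited} if its Fourier transform is supported in $[-1,1]$.

\begin{Lemma}\label{harmonic}
Let $\varrho$ be a positive measure on $\R$ with $\sup_E\varrho([E,E+1])<\infty$, such that $\int G\,d\varrho=\int G\,dx$ for all band-limited Schwartz functions $G$. Let $0<\sigma<\pi$. Then there are $k$ and $E$ such that the functions
$$v_0(x)=\hat f_k(x-E),\qquad v_1(x)=\frac{v_0(x)}{(x-E)^2+\kappa^2}$$
satisfy, in $L^2(\varrho)$,
$$s:=\frac{\|(x-E)v_1\|^2}{\|v_1\|^2}\leq\sigma^2,\qquad w:=\frac{\langle v_1,v_0\rangle^2}{\|v_1\|^2\|v_0\|^2}\geq m(\sigma).$$
\end{Lemma}

{\em Proof:} The hypothesis extends to band-limited $G=O((1+|x|)^{-2})$. To see this, apply it to $G((1-\eta)x)G_0(\eta x)$, where $G_0$ is a band-limited Schwartz function with $G_0(0)=1$, and let $\eta\to0$. In particular $\|v_0\|^2=\int\hat f_k^2\,dx$. The function
$$Y(E,\kappa)=\frac1\pi\int\frac{\kappa\,d\varrho(x)}{(x-E)^2+\kappa^2}-1$$
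is harmonic for $\kappa>0$, and bounded on each half-plane $\kappa\geq\kappa_0>0$.

Since $f_k$ is real and even, $c:=\hat f_k(\pm i\kappa)^2>0$. By Paley--Wiener, $(\hat f_k(x)^2-c)/(x^2+\kappa^2)$ is band-limited. Lemma~\ref{well} therefore gives
$$\langle v_1,v_0\rangle=\frac{\|v_0\|^2}{\beta}+\frac{c\pi}{\kappa}Y(E,\kappa).$$
Also $s+\kappa^2=\langle v_1,v_0\rangle/\|v_1\|^2$. Hence
\begin{equation}\label{tangent}
Y(E,\kappa)\geq0\quad\Longrightarrow\quad s+\kappa^2\leq\beta w.
\end{equation}

Choose $k_0<\sigma$, and $k_1>k_0$ with $\sin^2(k_1/2)\geq m(\sigma)$. Let $\kappa_0<\kappa_1$ be the corresponding heights. We claim that some path in $\{Y\geq0\}$ joins height $\kappa_1$ to height $\kappa_0$. This is clear if $Y\equiv0$. Otherwise $Y$ is not identically zero at height $\kappa_1$. But $\int G(E)Y(E,\kappa_1)dE=0$ for every band-limited Schwartz $G\geq0$, so $Y>0$ somewhere at that height. Let $\Omega$ be the component of $\{Y>0\}$ containing such a point. If $\Omega$ stayed above height $\kappa_0$, then $Y1_\Omega$ would be a bounded nonconstant subharmonic function on the plane, which is impossible. This proves the claim.

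At the top of the path, (\ref{tangent}) gives $w\geq\sin^2(k_1/2)\geq m(\sigma)$, so we are done if $s\leq\sigma^2$ there. At the bottom, (\ref{tangent}) and $w\leq1$ give $s\leq k_0^2<\sigma^2$. In the remaining case, continuity gives a point of the path with $s=\sigma^2$. There $w\geq m(\sigma)$ by (\ref{tangent}) and (\ref{defm2}). $\Box$

\subsection{A wave packet near $\xi$}
Let $d=2$, $\lambda=\lambda_\xi$ and $U(t)=e^{-it\sqrt{-\Delta}}$. Fix a small $\delta>0$, and for $\hbar\to0$ put $T=(1-6\delta)|\log\hbar|/\lambda$.

\begin{Lemma}\label{packet}
There are a constant $t_1$ and unit vectors $u=u_\hbar$, spectrally supported in $|\hbar\sqrt{-\Delta}-1|\leq\hbar^{1/4}$, such that:
\begin{enumerate}
\item[(i)] if $a\in C_c^\infty(T^*M)$ equals $1$ near $\xi$, then $\Op_\hbar(a)U(t)u=U(t)u+O(\hbar^\infty)$ for $|t|\leq T/2$;
\item[(ii)] $\langle U(t)u,u\rangle=O(\hbar^\infty)$ for $t_1\leq|t|\leq T$.
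\end{enumerate}
\end{Lemma}

{\em Proof:} Extend $\Phi^t$ homogeneously to $T^*M\setminus0$. Take $q$ on the local unstable curve of a point of $\xi$, at distance $\hbar^{1/2-2\delta}$ from that point. By bounded distortion,
\begin{equation}\label{escape}
\operatorname{dist}(\Phi^tq,\xi)\asymp\hbar^{1/2-2\delta}e^{\lambda t},\qquad|t|\leq T/2.
\end{equation}
Let $u$ be a coherent state centered at $q$. The spectral cutoff changes it only by $O(\hbar^\infty)$.

Put $\lambda'=\lambda(1+\delta/2)$, and fix $t_0$ with $2\|d\Phi^{\pm t_0}\|\leq e^{\lambda't_0}$ near $\xi$. For $|n|t_0\leq T/2$, let $b_n$ be a cutoff to the ball about $\Phi^{nt_0}q$ of radius $\hbar^{1/2-\delta}e^{\lambda'|n|t_0}$, equal to $1$ on the concentric ball of two thirds that radius. These balls lie within $O(\hbar^\delta)$ of $\xi$, and the $b_n$ form a bounded family in the symbol class $S_{1/2-\delta}$. Egorov's theorem for bounded times in this class \cite{Zw} gives, uniformly in $n\geq0$,
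$$(1-\Op_\hbar(b_{\pm(n+1)}))U(\pm t_0)\Op_\hbar(b_{\pm n})=O(\hbar^\infty).$$
There are only $O(|\log\hbar|)$ steps. So for $|t|\leq T/2$, the state $U(t)u$ is microlocalized in the ball about $\Phi^tq$ of radius $C\hbar^{1/2-5\delta/4}e^{\lambda|t|}$. This proves (i).

By (\ref{escape}), once $t$ exceeds a constant the balls at times $t$ and $-t$ are separated by much more than their radius. Thus $\langle U(2t)u,u\rangle=\langle U(t)u,U(-t)u\rangle=O(\hbar^\infty)$, which is (ii). $\Box$

\subsection{Proof of Theorem~\ref{lower}}
Fix $0<\sigma<\min(\pi,\epsilon/2\lambda)$, and take $\delta$ so small that $2\sigma\lambda/(1-6\delta)<\epsilon$. Choose a real even $\theta\in C_c^\infty(\R)$ equal to $1$ on $[-t_1,t_1]$, and set
$$S(x)=\frac1{2\pi}\int\theta(t)\langle U(t)u,u\rangle e^{itx}dt.$$
This real function has integral $1$ and decays rapidly away from the spectral support of $u$. So $S_0=\max|S|\gtrsim\hbar$, and the maximum is attained at some $x_0\sim\hbar^{-1}$. Bernstein's inequality gives $|S'|\lesssim S_0$.

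Let $\mathsf X=T(\sqrt{-\Delta}-x_0)$, and let $\varrho_\hbar$ be $T/S_0$ times the spectral measure of $\mathsf X$ at $u$. By Lemma~\ref{packet}(ii), for band-limited Schwartz $G$ and uniformly in $E$,
$$\int G(x-E)\,d\varrho_\hbar(x)=\int G(x-E)\frac{S(x_0+x/T)}{S_0}\,dx+O(\hbar^\infty).$$
Taking $G\geq0$ shows that $\varrho_\hbar([E,E+1])$ is uniformly bounded, and that $S(x_0)=+S_0$ for small $\hbar$. Along a subsequence, $\varrho_\hbar$ therefore converges to a measure $\varrho$ as in Lemma~\ref{harmonic}. The convergence holds against all continuous functions that are $O((1+|x|)^{-2})$.

Take $k,E,v_0,v_1$ from that lemma, and put $\psi=v_1(\mathsf X)u$, $\psi'=v_0(\mathsf X)u$ and $r=x_0+E/T$. Then
$$\|(\Delta+r^2)\psi\|\leq(2+o(1))\frac{r\sigma}{T}\|\psi\|,\qquad
\frac{|\langle\psi,\psi'\rangle|^2}{\|\psi\|^2\|\psi'\|^2}\geq m(\sigma)-o(1).$$
In particular $\psi/\|\psi\|$ is an $(\epsilon/\log r)$-quasimode for small $\hbar$. Moreover
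$$\psi'=\int_Jf_k(t)e^{itTr}U(tT)u\,dt,\qquad\|\psi'\|^2\asymp S_0/T.$$
By Lemma~\ref{packet}(i), $\Op_\hbar(a)\psi'=\psi'+o(\|\psi'\|)$ whenever $a=1$ near $\xi$. Cauchy--Schwarz now shows that any quantum limit of $\psi/\|\psi\|$ has $\int|a|^2d\mu\geq m(\sigma)$. Hence $\mu(\xi)\geq m(\sigma)$, and by invariance $\mu\geq m(\sigma)\delta_\xi$.

The set of quantum limits of $(\epsilon/\log r)$-quasimodes is weak-* closed, by a diagonal argument. Letting $\sigma$ increase to $\min(\pi,\epsilon/2\lambda)$ proves the first assertion. Any invariant $\nu$ is a weak-* limit of measures $\delta_{\xi_n}$ \cite{Si}, and then $\lambda_{\xi_n}\to\lambda_\nu$. The second assertion follows by closedness. $\Box$

\section{A Weighted Propagation Estimate}\label{weighted}

From now on $d\geq2$. Let $\varphi^u\in C(S^*M)$ be the trace of the second fundamental form of the unstable horospheres, so that $\lambda_\nu=\int\varphi^ud\nu$. Let
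$$P(f)=\sup_\nu\Big(h_{KS}(\nu)+\int f\,d\nu\Big)$$
be the topological pressure \cite{Wa}.

For a large integer $r$, put
$$H=\frac{-\Delta-r^2}{2r},\qquad\Pi=1_{[-\sqrt r,\sqrt r]}(H),\qquad\Pi_R=1_{[-R,R]}(H).$$
Given a real $a\in C^\infty(S^*M)$, extend it to a compactly supported symbol, and let $A=\Pi\Op_{1/r}(a)\Pi$, using a self-adjoint quantization. On the range of $\Pi$, G\aa rding's inequality gives $\min a-o(1)\leq A\leq\max a+o(1)$. On this range define
$$G_z(t)=e^{t(-iH+zA)},\qquad t\geq0,\ z\in\mathbb C.$$
Then $\|G_z(t)\|\leq e^{t|\re z|\,\|A\|}$, and $G_z(t)$ is unitary when $\re z=0$.

\begin{Proposition}\label{key}
Assume one of the following:
\begin{enumerate}
\item[(I)] the metric is arbitrary, and $P(a-\frac12\varphi^u)\leq0$;
\item[(II)] the metric is $g_\omega$, with $\omega$ outside a null set that does not depend on $a$, and $P(2a-\varphi^u)\leq0$.
\end{enumerate}
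Then for all fixed $K$ and $R$,
$$\|G_{\zeta/\log r}(t)\Pi_R\|\leq e^{\frac{d-1}2\re\zeta}+o(1),$$
uniformly for $0\leq t\leq K\log r$, $\re\zeta\geq0$ and $|\zeta|\leq K$.
\end{Proposition}

By Duhamel's formula, changing $A$ by $\eta$ in norm changes the left side by $O_K(\eta)$. We may therefore assume that the pressure is strictly negative, and that $a$ belongs to a fixed countable family of real fibrewise polynomial functions on $T^*M$, dense on compact sets. We may also take $A=\Pi\mathcal A\Pi$, where $\mathcal A$ is the symmetric part of a fixed semiclassical differential operator with principal symbol $a$.

\subsection{Spherical waves}
Write $M=\Gamma\backslash\widetilde M$. Fix $\iota>0$ with $20\iota$ below the injectivity radius of all the metrics considered. For $y\in\widetilde M$, let $\rho=\operatorname{dist}(y,\cdot)$ and $X=\nabla\rho$. A function $f$ on $\{\rho\geq\iota/2\}$, depending on $\omega$, is {\bf tame} if
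$$|\nabla^n\partial_\omega^\alpha f|\leq C(1+\rho)^C$$
for all $n$ and $\alpha$. Here $C$ may depend on $n$ and $|\alpha|$, but not on $y$, $\omega$, $t$, or on which $\omega_k$ are differentiated. In case (I) there is no parameter $\omega$.

\begin{Lemma}\label{tame}
The function $\rho$ is tame. Let $F$ be tame.
\begin{enumerate}
\item[(a)] If $Xf=F$, and $f$ vanishes near $\{\rho\leq\iota/2\}$, then $f$ is tame.
\item[(b)] If $(\partial_t+X)f=F$ for $t\geq0$, $f(0,\cdot)$ is tame, and $f,F$ are supported in $\{\iota\leq\rho-t\leq2\iota\}$, then $f$ is tame.
\end{enumerate}
\end{Lemma}

{\em Proof:} By Hessian comparison, $0\leq\nabla^2\rho\leq C$ on $\{\rho\geq\iota/2\}$. Let $\mathcal U$ act on an $n$-tensor by applying $\nabla^2\rho$ in each slot and summing. It is a nonnegative operator. Consequently a tensor satisfying
\begin{equation}\label{transport}
\nabla_X\mathcal T+\mathcal U\mathcal T=\mathcal R
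\end{equation}
has $X|\mathcal T|\leq|\mathcal R|$. Polynomial bounds on $\mathcal R$ thus give polynomial bounds on $\mathcal T$, by integration along rays.

Differentiate $|\nabla\rho|^2=1$ a total of $n\geq3$ times and commute derivatives. This gives (\ref{transport}) for $\mathcal T=\nabla^n\rho$, with $\mathcal R$ a polynomial in the $\nabla^j\rho$, $1\leq j<n$, and in derivatives of the curvature. The data on $\{\rho=\iota/2\}$ are bounded by compactness. By induction, all $\nabla^n\rho$ are polynomially bounded.

Differentiating $Xf=F$ gives (\ref{transport}) for $\mathcal T=\nabla^nf$. Now $\mathcal R$ is $\nabla^nF$ plus terms linear in the $\nabla^jf$, $j<n$, with polynomially bounded coefficients. This bounds the spatial derivatives in (a). The same argument along the characteristics of $\partial_t+X$, which have length at most $\rho$, treats (b).

Finally, the $\omega$-derivatives of $g_\omega$ of each order are bounded in $C^\infty$, uniformly in the indices. Applying $\partial^\alpha_\omega$ to $g_\omega^{-1}(d\rho,d\rho)=1$ expresses $X\partial_\omega^\alpha\rho$ through $\omega$-derivatives of $d\rho$ of lower order. The data for $\partial_\omega^\alpha\rho$ near $\{\rho=\iota/2\}$ are bounded, by smooth dependence of short geodesics on the metric. The same differentiation applies to the equations for $f$. Induction on $|\alpha|$ completes the proof. $\Box$

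\medskip
Choose $\chi\in C_c^\infty((\iota,2\iota))$ such that $\hat\chi$ has no real zeros. (Multiply any nonzero bump function by $e^{st}$, for generic real $s$.) Let $\Theta$ be the volume density in polar coordinates about $y$, and let $\mathcal S$ be the operator on $M$ with kernel
$$r^{\frac{d-1}2}e^{ir\rho}\chi(\rho)\Theta^{-1/2}.$$
We use a standard consequence of the Hadamard parametrix for bounded times (see \cite{Be} and \cite[\S5.1]{So}). For each fixed metric, $\hat\chi(\sqrt{-\Delta}-r)=C_d\mathcal S+o(1)$ in operator norm, with a constant $C_d\neq0$. Setting $\mathcal C_R=C_d\,\hat\chi(\sqrt{-\Delta}-r)^{-1}\Pi_R$, we obtain
\begin{equation}\label{reproduce}
\Pi\mathcal S\mathcal C_R=\Pi_R+o(1),\qquad\|\mathcal C_R\|=O_R(1).
\end{equation}

Now let $\re z=1$ and $|z|\leq K'$, for a fixed $K'$. Let $\chi_0$ be a smooth cutoff vanishing near $[0,\iota/2]$ and equal to $1$ on $[\iota,\infty)$. Define a tame function $V$ by
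$$XV=\chi_0(\rho)\big(z\,a(x,d\rho)-\tfrac12\Delta\rho\big),\qquad V=0\text{ near }y.$$

\begin{Lemma}\label{wkb}
There is a tame function $b(t,x)$, with bounds uniform in $r$ and $z$ and supported in $\{\iota\leq\rho-t\leq2\iota\}$, such that the operator $W(t)$ with kernel
\begin{equation}\label{defW}
W(t,x,y)=\sum_{\gamma\in\Gamma}e^{ir\rho(\gamma x)+V(\gamma x)}\,b(t,\gamma x)
\end{equation}
satisfies $G_z(t)\Pi\mathcal S=r^{\frac{d-1}2}\Pi W(t)+O(r^{-1})$ for $0\leq t\leq K\log r$.
\end{Lemma}

{\em Proof:} We have $iH(e^{ir\rho}f)=e^{ir\rho}(X+\frac12\Delta\rho-\frac i{2r}\Delta)f$. So on $\{\rho\geq\iota\}$,
$$e^{-ir\rho-V}(\partial_t+iH-z\mathcal A)e^{ir\rho+V}=\partial_t+X-\sum_{l\geq1}r^{-l}\mathcal L_l,$$
where the sum is finite and the $\mathcal L_l$ are spatial differential operators with tame coefficients. Put $b=\sum_{j<N}r^{-j}b_j$, where
$$(\partial_t+X)b_j=\sum_{1\leq l\leq j}\mathcal L_lb_{j-l},\qquad b_0(0,\cdot)=e^{-V}\chi(\rho)\Theta^{-1/2},$$
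and $b_j(0,\cdot)=0$ for $j\geq1$. By Lemma~\ref{tame}, each $b_j$ is tame, and $r^{(d-1)/2}W(0)=\mathcal S$.

The number of terms in (\ref{defW}), the factors $|e^V|$, and $\|G_z(t)\|$ are all at most $r^C$, with $C$ independent of $N$. So $(\partial_t+iH-z\mathcal A)W=O(r^{C'-N})$, with $C'$ independent of $N$. The formula for $H$ also shows that $H^nW=O(r^{C'}(\log r)^{C_n})$ for every $n$. Since $|H|>\sqrt r$ on the range of $1-\Pi$, it follows that $(1-\Pi)W=O(r^{-\infty})$ in every Sobolev norm. Hence $(\partial_t+iH-zA)\Pi W=O(r^{C'-N})$. Duhamel's formula gives the result for $N$ large. $\Box$

\subsection{Summing over geodesics}
Let $x,y$ lie in a fixed bounded fundamental domain. Let $I$ be the set of $\gamma$ with $\operatorname{dist}_{g_0}(y,\gamma x)\leq C\log r$, where $C$ is large enough that $I$ contains every term contributing to (\ref{defW}), for every $\omega$. Put
$$Z(x,y)=1+\sum_{\gamma\in I}e^{2\re V(\gamma x)}.$$
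The following estimate is proved in the next section.

\begin{Proposition}\label{moments}
For the metrics (\ref{model}) and each fixed integer $p\geq1$,
$$\mathbb E\,\big|Z(x,y)^{-1/2}W(t,x,y)\big|^{2p}\leq r^{o(1)},$$
uniformly in $x$, $y$, $0\leq t\leq K\log r$, and $z$ with $\re z=1$, $|z|\leq K'$.
\end{Proposition}

{\em Proof of Proposition~\ref{key}:} Spheres are more curved than horospheres, so $\Delta\rho\geq\varphi^u(x,d\rho)$. Thus $\re V(\gamma x)$ is at most $O(1)$ plus the integral of $a-\frac12\varphi^u$ along the geodesic from $y$ to $\gamma x$.

Consider the geodesics from $y$ to $x$ in $M$ with length in $[n\iota,(n+1)\iota)$. Their initial vectors are $(n\iota,\iota)$-separated, since otherwise two of their lifts would end within $3\iota$ of each other. By the description of pressure through separated sets \cite{Wa}, the sum $\sum_\gamma\exp\int_y^{\gamma x}f$ is therefore bounded, uniformly in $x$ and $y$, whenever $P(f)<0$.

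We claim that, for every $K$ and $K'$,
\begin{equation}\label{line}
\|G_z(t)\Pi\mathcal S\|\leq r^{\frac{d-1}2+o(1)}\qquad(\re z=1,\ |z|\leq K',\ t\leq K\log r).
\end{equation}
In case (I), the triangle inequality gives $|W|\lesssim(\log r)^C$, and (\ref{line}) follows from Lemma~\ref{wkb}.

In case (II), Proposition~\ref{moments} with the inequalities of H\"older and Markov gives
$$\mathbb P\big(\|Z^{-1/2}W(t)\|_{L^2(M\times M)}>r^\eta\big)\leq r^{-2p\eta+o(1)}$$
for all $\eta>0$ and $p$. Restrict $t$ to integers and $z$ to a net of spacing $r^{-C_1}$. This leaves polynomially many events for each integer $r$. By Borel--Cantelli, almost surely none of them occurs for large $r$. We discard the resulting null sets, for the countably many $a$ and all $K,K',1/\eta\in\mathbb N$. For the remaining $\omega$, the condition $P(2a-\varphi^u)<0$ implies $Z=O(1)$. The Hilbert--Schmidt bound and Lemma~\ref{wkb} then give (\ref{line}) on the net. Since $\|G_z(s)\|=O(1)$ for $s\leq1$ and $\|\partial_zG_z(t)\|\leq r^C$, it holds everywhere if $C_1$ was chosen large.

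Now fix $\eta>0$ and consider the bounded holomorphic function
$$F(z)=r^{\eta z^2}G_z(t)\Pi\mathcal S\mathcal C_R,\qquad0\leq\re z\leq1.$$
On $\re z=0$, unitarity and (\ref{reproduce}) give $\|F\|\leq1+o(1)$. On $\re z=1$ we have $\|F\|\leq r^{\frac{d-1}2+2\eta}$ for large $r$. This follows from (\ref{line}) for $|z|\leq K'$. For $|z|>K'$ it follows from the Gaussian factor and the bound $\|G_z(t)\|\leq r^C$, once $K'$ is large. The three lines theorem gives
$$\|F(\zeta/\log r)\|\leq(1+o(1))\,e^{(\frac{d-1}2+2\eta)\re\zeta}.$$
At $z=\zeta/\log r$ we have $r^{\eta z^2}\to1$ and $\|G_z(t)\|=O(1)$. Use (\ref{reproduce}) once more, and let $\eta\to0$. $\Box$

\section{A Non-stationary Phase Estimate}\label{cancellation}

We now prove Proposition~\ref{moments}. Only the first
$$N_r=\big\lceil\exp\big((\log\log r)^3\big)\big\rceil$$
random variables will be used. Note that $N_r=r^{o(1)}$, and that $c_k\geq r^{-o(1)}$ for $k\leq N_r$.

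\begin{Lemma}\label{partners}
Fix $p$ and $C_0$. In $(M,g_\omega)$, consider $p$-tuples of geodesics from $y$ to $x$, with lengths in $[\iota,C_0\log r]$. Given one tuple $(\alpha_1,\dots,\alpha_p)$, the number of tuples $(\alpha'_1,\dots,\alpha'_p)$ with
\begin{equation}\label{close}
\Big|\sum_i\int_{\alpha_i}e_k\,ds-\sum_i\int_{\alpha'_i}e_k\,ds\Big|\leq r^{-1/4}\qquad\text{for all }k\leq N_r
\end{equation}
is at most $\exp(O(\log r/\log\log r))$, uniformly in $\omega$, $x$, $y$ and the given tuple.
\end{Lemma}

{\em Proof:} Put $\delta=\exp(-(\log\log r)^2)$, and let $\alpha'$ be one of the $\alpha'_i$.

First we show that $\alpha'$ lies within $\delta$ of $\bigcup_i\alpha_i$. Suppose a point $x_0$ of $\alpha'$ does not. Take a bump function $0\leq f\leq1$, supported in $B(x_0,\delta)$ and equal to $1$ on $B(x_0,\delta/2)$, with $\|f\|_{C^n}\lesssim_n\delta^{-n}$. Its integrals over the two tuples differ by at least $\delta/2$. On the other hand, write $f=\sum f^{(k)}e_k$. We have $|f^{(k)}|\lesssim1$, and Weyl's law and Sobolev embedding give $\sum_{k>N_r}|f^{(k)}|\,\|e_k\|_\infty\lesssim\delta^{-C}N_r^{-1}$. By (\ref{close}), the two integrals differ by
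$$O\big(N_rr^{-1/4}+\delta^{-C}N_r^{-1}\log r\big)=o(\delta),$$
a contradiction.

Next we compare directions. Cut the $\alpha_i$ into $O(\log r)$ arcs of length at most $\iota$. Any point $\alpha'(s)$ lies on a subarc of $\alpha'$ of length $\iota$. By pigeonholing, this subarc contains two points, at distance $\gtrsim1/\log r$ from each other, that are within $\delta$ of the same short arc of some $\alpha_i$. Short geodesics depend smoothly on their endpoints. So at the first of these points, the tangent vector of $\alpha'$ is within $O(\delta\log r)$ of a tangent vector of $\alpha_i$ or its negative.

Extend the geodesics to all times. The time-$t$ flow has Lipschitz constant $O(e^{C|t|})$. Hence, with $L=c\log(1/\delta)$ and $c>0$ small, there are an index $i$, a sign, and $u\in\iota\mathbb Z$ with $|u|\lesssim\log r$, such that
$$\operatorname{dist}\big(\alpha'(s+t),\alpha_i(u\pm t)\big)\leq2\iota\qquad(0\leq t\leq L).$$
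Call $(i,\pm,u)$ a label at $s$. There are $O(\log r)$ possible labels.

Record the integer part $n$ of $\operatorname{length}(\alpha')/\iota$, together with a label at each of the times $s=0,L,2L,\ldots$ up to $n\iota$. Two geodesics from $y$ to $x$ with the same record stay within $4\iota$ of each other up to time $n\iota$. Their lifts from $y$ then end within $6\iota$ of each other, so they coincide. The number of records is at most
$$(C\log r)^{2+C\log r/L}=\exp\big(O(\log r/\log\log r)\big).$$
Raising this to the power $p$ proves the lemma. $\Box$

\medskip
{\em Proof of Proposition~\ref{moments}:} Write
$$Z^{-1/2}W=\sum_{\gamma\in I}e^{ir\rho(\gamma x)}w_\gamma,\qquad w_\gamma=Z^{-1/2}e^{V(\gamma x)}b(t,\gamma x).$$
Since $V$ is tame, $|\partial^\alpha_\omega Z|\lesssim(\log r)^{C}Z$. Since also $b$ is tame and $|e^V|\leq Z^{1/2}$,
\begin{equation}\label{amplitudes}
|\partial_\omega^\alpha w_\gamma|\lesssim(\log r)^{C},\qquad\sum_\gamma|w_\gamma|^2\lesssim(\log r)^C,
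\end{equation}
with constants depending only on the order of differentiation and the fixed data.

Expand the $2p$-th moment as a sum over $\vec\gamma,\vec\gamma'\in I^p$ of the terms
$$\mathbb E\big[e^{ir\ell}w_{\vec\gamma}\overline{w_{\vec\gamma'}}\big],\qquad
\ell=\sum_i\rho(\gamma_ix)-\sum_i\rho(\gamma_i'x),\qquad w_{\vec\gamma}=\prod_iw_{\gamma_i}.$$
Let $\Xi=(\partial_{\omega_k}\ell)_{k\leq N_r}$. Split each term with a smooth cutoff in $r^{2/3}|\Xi|^2$, into a part where $|\Xi|\geq r^{-1/3}$ and a part where $|\Xi|\leq2r^{-1/3}$.

In the first part, integrate by parts in $\omega_1,\dots,\omega_{N_r}$, using the vector field $\Xi\cdot\nabla_\omega/(ir|\Xi|^2)$. There are no boundary terms, because the density is smooth and compactly supported. Its derivatives of each order have $L^1$ norms bounded independently of $N_r$. By (\ref{amplitudes}), the tameness of $\rho$, and $N_r=r^{o(1)}$, each integration gains $r^{-1}r^{2/3+o(1)}$. Since $|I|\leq r^C$, these parts contribute $O(r^{-\infty})$ in total.

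For the second part, fix $\omega$. Write $\vec\gamma\sim\vec\gamma'$ if both amplitudes are nonzero and $|\Xi|\leq2r^{-1/3}$. This relation is symmetric. By the first variation formula, $\partial_{\omega_k}\rho(\gamma x)$ is $c_k$ times the integral of $e_k$ along the corresponding geodesic. So $\vec\gamma\sim\vec\gamma'$ implies (\ref{close}) for large $r$. By Lemma~\ref{partners}, each tuple is related to at most $r^{o(1)}$ others. Therefore
$$\sum_{\vec\gamma\sim\vec\gamma'}|w_{\vec\gamma}||w_{\vec\gamma'}|
\leq\sum_{\vec\gamma\sim\vec\gamma'}|w_{\vec\gamma}|^2
\leq r^{o(1)}\Big(\sum_\gamma|w_\gamma|^2\Big)^p\leq r^{o(1)},$$
uniformly in $\omega$. Taking expectations finishes the proof. $\Box$

\section{Delocalization and the Proofs of Theorems~\ref{threshold} and \ref{upper}}\label{deloc}

We use the following classical facts.
\begin{itemize}
\item The defect $\mathcal E(\nu)=\lambda_\nu-h_{KS}(\nu)$ is nonnegative, and vanishes only for Liouville measure \cite{BR}. It is the average of the defects of the ergodic components of $\nu$.
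\item Entropy is upper semicontinuous, since the flow is expansive. By compactness it follows that if continuous functions $f_n$ decrease to $f$, possibly with values $-\infty$, then $P(f_n)\to\sup_\nu(h_{KS}(\nu)+\int f\,d\nu)$.
\item (Fej\'er--Riesz--Akhiezer, \cite[\S7.5]{Bo}.) A nonnegative integrable function on $\R$ that extends to an entire function of exponential type at most $1$ equals $|\hat f|^2$ for some $f\in L^2(J)$.
\end{itemize}

Let $\mu\in\mathcal Q_\epsilon$ be the limit of $\psi=\psi_j$, and put $r=\lfloor r_j\rfloor$. There are bounded real numbers $E_j$ with $\|(H-E_j)\psi\|\leq(\epsilon/2+o(1))/\log r$. Projecting and renormalizing, we may assume $\psi=\Pi\psi$. For a constant $\Lambda>0$, set
$$\HH=\frac{(d-1)\log r}{\Lambda}(H-E_j),\qquad\sigma=\frac{(d-1)\epsilon}{2\Lambda},$$
so that $\|\HH\psi\|\leq\sigma+o(1)$.

Suppose that $b$ is a real smooth function on $S^*M$, that $\eta\geq0$, and that $a=\frac\Lambda2(b-\eta)$ satisfies (I) or (II). Put $B=\Pi\Op_{1/r}(b)\Pi$. Then, for $v=\psi$ and for $v=B\psi$,
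\begin{equation}\label{rescaled}
\|e^{t(-i\HH+\zeta B)}v\|\leq e^{(1+\eta t)\re\zeta}\|v\|+o(1),
\end{equation}
locally uniformly in $t\geq0$ and $\re\zeta\geq0$. Indeed, for $\Pi_Rv$ in place of $v$ this is Proposition~\ref{key}, with $t$ and $\zeta$ rescaled. Since $[H,\Op_{1/r}(b)]=O(1)$, we have $\|Hv\|=O(1)$ and so $\|v-\Pi_Rv\|=O(1/R)$. The propagator in (\ref{rescaled}) is bounded uniformly in $r$, so we may let $R\to\infty$ after $r\to\infty$.

The use of factorization below follows the idea of the bound for nilpotent contractions in \cite{HH}.

\subsection{Full concentration}
{\em Proof of Theorem~\ref{threshold}:} Sufficiency follows from Theorem~\ref{lower}. Conversely, suppose $\mu=\delta_\xi$, and take $\Lambda=\lambda_\xi$. We must show $\sigma\geq\pi$.

Let $b=1-Nb_0$, where $b_0\geq0$ is smooth and vanishes exactly on $\xi$. As $N\to\infty$, the pressure $P(\frac\Lambda2b-\frac12\varphi^u)$ tends to $\frac12(\Lambda-\lambda_\xi)=0$. So for each integer $n$ we can choose $N$ such that (I) holds with $\eta=1/n$. Subtracting $o(1)$ from $B$, we may assume $B\leq1$. Since $b=1$ on $\xi$, we have $\|(1-B)\psi\|\to0$.

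Put $D=i\HH+n(1-B)$ and $p(t)=\langle e^{-tD}\psi,\psi\rangle$ for $t\geq0$, with $p(-t)=\overline{p(t)}$. As $e^{-tD}$ is a contraction semigroup, $p$ is positive definite by the Sz.-Nagy dilation theorem. For $t\geq0$,
$$|p'(t)|\leq\sigma+o(1),\qquad|p''(t)|\leq\|D\psi\|\|D^*\psi\|\leq\sigma^2+o(1),$$
and $\re p'(0)=o(1)$. By (\ref{rescaled}) with $\zeta=n$, we also have $|p(t)|\leq e^{n(1-t)+t}+o(1)$.

Let $j\to\infty$ and then $n\to\infty$, along subsequences. We obtain a continuous positive definite function $p$, supported in $[-1,1]$, with $p(0)=1$ and $1-\re p(t)\leq\sigma^2t^2/2$. By factorization, $p(t)=\frac1{2\pi}\int|\hat f(x)|^2e^{itx}dx$ for a unit vector $f\in L^2(J)$. Fatou's lemma gives $\frac1{2\pi}\int x^2|\hat f|^2dx\leq\sigma^2$. So $f\in H^1(\R)$ is supported in an interval of length $1$ and has $\|f'\|\leq\sigma$. Wirtinger's inequality gives $\sigma\geq\pi$. $\Box$

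\subsection{Partial concentration}
From here on, the metric is $g_\omega$, with $\omega$ outside the null set of Proposition~\ref{key}.

\begin{Proposition}\label{budget}
Let $f:S^*M\to[0,\Lambda]$ be upper semicontinuous, and suppose that $\int f\,d\nu\leq\mathcal E(\nu)$ for every ergodic $\nu$. Then every $\mu\in\mathcal Q_\epsilon$ satisfies
$$\int f\,d\mu\leq\Lambda\,m\Big(\frac{(d-1)\epsilon}{2\Lambda}\Big).$$
\end{Proposition}

{\em Proof:} By continuity of $m$ we may assume $\sup f<\Lambda$. Put $w=\Lambda^{-1}\int f\,d\mu$, and choose smooth functions $0<b_n<1$ decreasing to $f/\Lambda$. The hypothesis on $f$ extends to all invariant measures, so $P(\Lambda b_n-\varphi^u)\leq\Lambda\eta_n$ for some $\eta_n\downarrow0$. Thus (II) holds for $a=\frac\Lambda2(b_n-\eta_n)$.

Let $n$ tend to infinity sufficiently slowly with $j$. By (\ref{rescaled}), we obtain operators $0\leq B\leq1$ with $\langle B\psi,\psi\rangle\to w$ and
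\begin{equation}\label{type}
|\langle e^{t(-i\HH+\zeta B)}B\psi,B\psi\rangle|\leq e^{\max(0,\re\zeta)}+o(1),
\end{equation}
locally uniformly in $t\geq0$ and $\zeta\in\mathbb C$. (For $\re\zeta\leq0$ the propagator is a contraction.)

Fix $k\in(0,\pi)$, with its $\kappa$ and $\beta$. By Montel's theorem, along a subsequence the entire functions
$$\int_0^Ke^{-\kappa t}\langle e^{t(-i\HH+\zeta B)}B\psi,B\psi\rangle\,dt$$
converge for each $K\in\mathbb N$. By (\ref{type}), their limits converge as $K\to\infty$ to an entire function $F$ with $|F(\zeta)|\leq\kappa^{-1}e^{\max(0,\re\zeta)}$. For $\re\zeta<\kappa$ the tails of the integrals are small uniformly in $j$, because $0\leq B\leq1$. So $q(z):=F(\kappa-z)$ satisfies
$$q(z)=\lim_j\langle u,B\psi\rangle,\qquad u=\big(i\HH+\kappa(1-B)+zB\big)^{-1}B\psi,\qquad\re z>0.$$
From the equation for $u$ and Cauchy--Schwarz,
$$\re z\,\langle Bu,u\rangle\leq\re\langle u,B\psi\rangle\leq\langle Bu,u\rangle^{1/2}\langle B\psi,\psi\rangle^{1/2}.$$
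Hence $0\leq\re q(z)\leq w/\re z$ for $\re z>0$.

The function $p(x)=\frac1\pi\re q(ix)$ is thus nonnegative on $\R$. It extends to the entire function $\frac1{2\pi}\big(q(ix)+\overline{q(i\bar x)}\big)$, of exponential type at most $1$. As $q$ is bounded on the right half-plane, Poisson's formula gives
$$\re q(s)=\int\frac{s\,p(x)}{s^2+x^2}dx\qquad(s>0).$$
Multiplying by $s$ and letting $s\to\infty$ shows $\int p\leq w$. Factorization and Lemma~\ref{well} now give
$$\re q(\kappa)\leq\kappa w/\beta.$$
On the other hand, by Cauchy--Schwarz,
$$\re q(\kappa)=\kappa\lim_j\langle(\HH^2+\kappa^2)^{-1}B\psi,B\psi\rangle\geq\frac{\kappa w^2}{\sigma^2+\kappa^2}.$$
Therefore $w\leq(\sigma^2+\kappa^2)/\beta$. Taking the infimum over $k$ gives $w\leq m(\sigma)$. $\Box$

\medskip
{\em Proof of Theorem~\ref{upper}:} For (a), apply Proposition~\ref{budget} with $f=\lambda_\xi1_\xi$ and $\Lambda=\lambda_\xi$. The hypothesis holds because $\mathcal E(\delta_\xi)=\lambda_\xi$, while every other ergodic measure gives $\xi$ no mass.

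For (b), consider the Borel set of points $v\in S^*M$ whose orbit averages converge to an ergodic measure $\nu_v$. It has full measure for every invariant measure. On it, $\mathcal E(\nu_v)$ is a bounded Borel function, with $\mu$-integral $\mathcal E(\mu)$. By Lusin's theorem this function is continuous on a compact subset $\mathcal K$ with $\mu(\mathcal K)$ arbitrarily close to $1$. Then $f(v)=\mathcal E(\nu_v)1_{\mathcal K}(v)$ is upper semicontinuous, and $\int f\,d\nu=\mathcal E(\nu)\nu(\mathcal K)\leq\mathcal E(\nu)$ for ergodic $\nu$. Proposition~\ref{budget} and $m(\sigma)\leq\sigma$ give $\int f\,d\mu\leq(d-1)\epsilon/2$. Letting $\mu(\mathcal K)\to1$, we get $\mathcal E(\mu)\leq(d-1)\epsilon/2$, which is (b).

When $\epsilon=0$ this says $\mathcal E(\mu)=0$, so $\mu$ is Liouville measure. This proves (c). $\Box$

\end{document}
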